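\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage{hyperref}
\setenumerate[1]{label=\upshape(\roman*)}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Sone{{\mathbb S}^1}
\newcommand\T{{\mathbf T}}
\newcommand\dist{\operatorname{dist}}
\newcommand\diam{\operatorname{diam}}
\newcommand\id{\operatorname{id}}
\newcommand\lev{\operatorname{lev}}
\newcommand\sub{\subset}
\newcommand\eps{\epsilon}
\newcommand\ga{\gamma}
\newcommand\ph{\varphi}
\newcommand\lt{\mathtt{l}}
\newcommand\rt{\mathtt{r}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Metric spheres and geodesic trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

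\begin{document}

\begin{abstract}
We prove that a metric $2$-sphere is doubling and linearly locally
connected if and only if it is quasisymmetrically equivalent to a mating
of two copies of one fixed geodesic tree along a transverse quasisymmetry
of the circle. This circle map determines the sphere up to quasisymmetry.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

To uniformize a class of metric spaces means to give a list of models
that represents each member of the class up to a suitable equivalence.
In quasiconformal geometry this equivalence is provided by
\emph{quasisymmetries}. These are the homeomorphisms $f\colon X\to Y$ for
which there is an increasing homeomorphism $\eta$ of $[0,\infty)$ such
that $d(x,y)\le t\,d(x,z)$ implies
$d(f(x),f(y))\le\eta(t)\,d(f(x),f(z))$.

Three conditions that are preserved by quasisymmetries will be relevant.
A space is \emph{doubling} if every ball is covered by a bounded number
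of balls of half the radius. It is of \emph{$L$-bounded turning} if any
two points $x,y$ lie in a continuum of diameter at most $L\,d(x,y)$. It is
\emph{linearly locally connected} (LLC) if for some $L\ge1$ it is of
$L$-bounded turning and
\begin{equation}\label{eq:llc}
\begin{gathered}
\text{any two points outside a ball $B(z,r)$}\\
\text{lie in a continuum outside $B(z,r/L)$.}
\end{gathered}
\end{equation}

Tukia and V\"ais\"al\"a \cite{TV} proved that a doubling arc of bounded
turning is quasisymmetrically equivalent to an interval. Bonk and Meyer
\cite{BM20} extended this to trees: a doubling tree of bounded turning,
also called a \emph{quasiconformal tree}, has a geodesic model.

In dimension two the corresponding class consists of the doubling LLC
$2$-spheres. It contains all boundaries of hyperbolic groups that are
$2$-spheres, and the visual spheres of expanding Thurston maps without
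periodic critical points (see \cite{Bo06,BM17}). Bonk and Kleiner
\cite{BK} showed that the Ahlfors $2$-regular members of the class are
\emph{quasispheres}, i.e., quasisymmetrically equivalent to the round
sphere. Other criteria for this were found later (see \cite{Ra,LRR}). In
general, however, a doubling LLC sphere is not a quasisphere. The double
of a square with the metric $|x-x'|+|y-y'|^{1/2}$ is an example.

In this paper we give models for the whole class. Every doubling LLC
sphere is obtained by gluing together two copies of a single geodesic
tree, and the only parameter is a quasisymmetry of the circle.

The tree is generated by the following \emph{rule} for planar trees.
Divide an edge into three equal parts. Then attach two new edges of the
same length as these parts, one on the left at the first division point,
and one on the right at the second. The result does not depend on the
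direction in which the edge is traversed. Let $T_0$ be a segment of
length $1$, and let $T_{n+1}$ arise by applying the rule to all edges of
$T_n$. We denote by $(\T,d_\T)$ the completion of $\bigcup_nT_n$ in its
path metric. The walks around the trees $T_n$ at constant speed converge
to a continuous surjection $\ph\colon\Sone\to\T$.

Let $h$ be an orientation-preserving homeomorphism of $\Sone$, and set
$\ph_+\coloneqq\ph$ and $\ph_-\coloneqq\ph\circ h$. For
$\sigma\in\{+,-\}$, a \emph{$\sigma$-chord} is a pair of distinct points
in $\Sone$ with the same image under $\ph_\sigma$. We call $h$
\emph{transverse} if there is $\eps>0$ such that
\begin{equation}\label{eq:trans}
|a-a'|\ge\eps\min\{|a-b|,|a'-b'|\}
\end{equation}
whenever $\{a,b\}$ is a $+$-chord and $\{a',b'\}$ is a $-$-chord. Then no
point belongs to chords of both signs. So we obtain an equivalence
relation on $\Sone$ by declaring $s\sim t$ if $\ph_+(s)=\ph_+(t)$ or
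$\ph_-(s)=\ph_-(t)$. The quotient $X_h$ is the \emph{mating} given by $h$,
and we write $\ga\colon\Sone\to X_h$ for the quotient map.

\begin{definition}\label{def:mating}
Two metrics $\rho_+,\rho_-$ on $\T$ form a \emph{matched pair} for $h$ if
both are quasisymmetrically equivalent to $d_\T$ by the identity map, and
\[
\diam_{\rho_+}\ph_+(I)\asymp\diam_{\rho_-}\ph_-(I)
\]
for all intervals $I\sub\Sone$. We abbreviate
$\rho_\sigma(\ph_\sigma(s),\ph_\sigma(t))$ to $\rho_\sigma(s,t)$. A metric
$d$ on $X_h$ is a \emph{mating metric} if for some matched pair we have
\begin{equation}\label{eq:min}
d(\ga(s),\ga(t))\asymp\min\{\rho_+(s,t),\rho_-(s,t)\}
\quad\text{for all }s,t\in\Sone.
\end{equation}
\end{definition}

So two points of a mating are close exactly if they are close in one of
the two trees. We can now state our main result.

\begin{theorem}\label{main}
A metric space is a doubling LLC $2$-sphere if and only if it is
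quasisymmetrically equivalent to $X_h$ with a mating metric, for some
transverse quasisymmetry $h$ of the circle.
\end{theorem}

It follows from two more precise statements. The first shows that every
transverse quasisymmetry produces a sphere, and that its quasisymmetry
class depends on $h$ alone. By a \emph{$K$-quasidisk} we mean a closed
Jordan region whose boundary is of $K$-bounded turning.

\begin{theorem}\label{thm:mate}
Let $h$ be a transverse quasisymmetry. Then the following statements are
true:
\begin{enumerate}
\item $X_h$ is a $2$-sphere and admits a mating metric.
\item Any two mating metrics on $X_h$ are quasisymmetrically equivalent
by the identity map.
\item Every mating metric is doubling and LLC. Moreover, $\ga$ maps each
interval $I\ne\Sone$ onto a $K$-quasidisk with $\ga(\partial I)$ on its
boundary, where $K$ is independent of $I$.
\end{enumerate}
\end{theorem}

In the other direction we do not even have to change the metric.

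\begin{theorem}\label{thm:unmate}
Every doubling LLC $2$-sphere is isometric to $X_h$ with a mating metric,
for some transverse quasisymmetry $h$.
\end{theorem}

\begin{cor}
Every doubling LLC $2$-sphere is filled by a closed curve that maps all
proper intervals onto uniform quasidisks.
\end{cor}

Spheres glued from two trees are known from several sources: the mating
of polynomials of Douady and Hubbard \cite{Do}, the curves of Cannon and
Thurston \cite{CT}, Meyer's work on iterates of expanding Thurston maps
\cite{Me13,Me}, and the random surfaces of Duplantier, Miller, and
Sheffield \cite{DMS}. In these cases the trees come from a dynamical
system or from a random process. No such structure is available in
Theorem~\ref{thm:unmate}, and the tree is prescribed in advance.

The topological theory was developed by Calegari and Loukidou \cite{CL}.
They call a sphere-filling curve a \emph{CaTherine wheel} if it maps
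intervals to disks and their endpoints to the boundary. They show that
such curves correspond to suitable pairs of laminations ``without perfect
fits''. The purely topological assertions in Theorem~\ref{thm:mate} are
instances of this correspondence; we include the short proofs. Condition
\eqref{eq:trans} is a scale-invariant way of excluding perfect fits, in
the spirit of bounded geometry for Kleinian groups \cite{Mi}. For the
welding of a single tree see the work of Lin and Rohde \cite{LR}.

Let us outline the proofs. Condition \eqref{eq:trans} says that at each
location and scale of the circle at most one of the two trees makes
long-range identifications. This allows us to define weights that imitate
the first tree at some scales and the second tree at others. The weights
give a matched pair, and the same dichotomy yields the geometric
properties of the mating. The use of weights to deform the metric on a
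tree is taken from \cite{BM20}.

The main difficulty lies in Theorem~\ref{thm:unmate}. We first construct
nested trivalent cell decompositions of the sphere in which disjoint
cells are uniformly separated. The point is that the constants must not
deteriorate from one level to the next. We then arrange the cells in
nested cyclic chains. The left and the right boundaries of these chains
form two trees. These are not copies of $\T$ level by level, but they
become so if at each level we add some small twigs from the next one.
This last step is a planar relative of the characterization of uniformly
branching trees in \cite{BM22} (see also \cite{IV}).

The paper is organized as follows. Section~\ref{s:aux} contains facts
about $\T$. Theorem~\ref{thm:mate} is proved in Sections~\ref{s:weights}
and~\ref{s:mating}. In Section~\ref{s:arcs} we prepare the construction
of the cell decompositions, which is carried out in
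Section~\ref{s:cells}. The two trees are obtained in
Section~\ref{s:circuits} and identified with $\T$ in
Section~\ref{s:recog}. We prove Theorem~\ref{thm:unmate} in
Section~\ref{s:unmate}, and end with some remarks in
Section~\ref{s:remarks}.

\subsection{Notation}
We write $a\lesssim b$ if $a\le Cb$ with a constant $C$ that does not
depend on the points, sets, and levels under consideration, and
$a\asymp b$ if $a\lesssim b\lesssim a$. We let $\Sone=\R/\Z$, with
distance $|s-t|$. Intervals $I\sub\Sone$ are closed and non-degenerate,
$I=\Sone$ is allowed, and $|I|$ is the length of $I$. We set
$I(t,r)\coloneqq\{s:|s-t|\le r\}$. Two pairs $\{s,t\}$ and $\{u,v\}$ are
\emph{linked} if each of the two intervals with endpoints $s,t$ contains
$u$ or $v$. The arc between two points $x,y$ of a tree is $[x,y]$. A
\emph{tip} is a vertex of degree one. Finally, $h_+\coloneqq\id$ and
$h_-\coloneqq h$.

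\section{Auxiliary facts}\label{s:aux}

We will use the following standard facts from \cite[Chapters 10, 11,
14]{He}. A quasisymmetry on a connected space distorts ratios of
diameters of intersecting sets at most by powers. Quasisymmetries extend
to completions. If a distance function is symmetric and satisfies the
triangle inequality up to multiplicative constants, then all its
sufficiently small powers are comparable to metrics. We call such a
function a \emph{quasimetric}.

An edge $e$ of $T_n$ has \emph{level} $\lev(e)\coloneqq n$. The edges that
arise from $e$ by repeated use of the rule \emph{grow on} $e$, and the
closure of their union is the \emph{piece} of $e$. It is a copy of $\T$
scaled by $3^{-n}$. All vertices of $T_n$ have degree $1$ or $3$, and
they keep their degree at later stages. If $e$ and $e'$ are disjoint
edges of $T_n$, then an arc joining their pieces contains a full edge of
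$T_n$. It follows that $\T$ is a compact doubling geodesic tree.

Each of the two sides of an edge $e$ of $T_n$ corresponds to an interval
in $\Sone$ of length $5^{-n}/2$. The map $\ph$ sends this interval into
the piece of $e$, and its endpoints to the endpoints of $e$. We also have
\begin{equation}\label{eq:linked}
[\ph(s),\ph(t)]\cap[\ph(u),\ph(v)]\ne\emptyset
\quad\text{if $\{s,t\}$ and $\{u,v\}$ are linked.}
\end{equation}
Indeed, this is true for the walk around a finite planar tree, and it
persists in the limit. Define
\[
\tau(s,t)\coloneqq\min\{|s-a|+|b-t|:\ph(a)=\ph(b)\},
\]
where $a=b$ is allowed. With $\alpha=\log3/\log5$ we have
\begin{equation}\label{eq:tau}
\diam\ph(I)\asymp|I|^\alpha\quad\text{and}\quad
d_\T(\ph(s),\ph(t))\asymp\tau(s,t)^\alpha .
\end{equation}
The first relation follows by comparing $I$ with sides of edges, and it
gives the upper bound in the second. For the lower bound suppose
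$d_\T(\ph(s),\ph(t))<3^{-n}$. Then $s$ and $t$ lie on sides of edges of
$T_n$ with a common vertex, and so $\tau(s,t)\le5^{-n}$.

A positive function $w$ on the set of intervals is a \emph{size function}
if there are $p,q>0$ such that
\begin{equation}\label{eq:size}
(|J|/|I|)^p\lesssim w(J)/w(I)\lesssim(|J|/|I|)^q
\quad\text{whenever }J\sub I.
\end{equation}
We set $w(t,r)\coloneqq w(I(t,r))$ and $w(t,0)\coloneqq0$. Two intervals
have comparable size if their lengths are comparable and not much smaller
than their distance. A homeomorphism $h$ of $\Sone$ is a quasisymmetry if
and only if $I\mapsto|h(I)|$ is a size function. In this case composition
with $h^{\pm1}$ preserves size functions. We call $w$ \emph{balanced} if
$w(a,r)\asymp w(b,r)$ whenever $\ph(a)=\ph(b)$ and $r>0$.

\begin{lemma}\label{lem:size}
\begin{enumerate}
\item Let $\rho$ be a metric on $\T$ that is quasisymmetrically
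equivalent to $d_\T$. Then $w(I)\coloneqq\diam_\rho\ph(I)$ is a size
function, and $\rho(\ph(s),\ph(t))\asymp w(t,\tau(s,t))$.
\item Let $w$ be a balanced size function and $\theta>0$ be sufficiently
small. Then there is a metric $\rho$ on $\T$, quasisymmetrically
equivalent to $d_\T$, with $\diam_\rho\ph(I)\asymp w(I)^\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first assertion follows from \eqref{eq:tau}. For the second note
that the sets $\{\ph(s),\ph(t)\}$ and $\ph(I(t,\tau(s,t)))$ intersect and
have comparable $d_\T$-diameters.

(ii) Since $w$ is balanced, we have $w(t,r)\asymp w(t',r)$ whenever
$\tau(t,t')\le r$. Together with \eqref{eq:tau} this shows that, up to a
bounded factor, $w(t,\tau(s,t))$ depends only on $\ph(s)$ and $\ph(t)$
and is a quasimetric on $\T$. Let $\rho$ be a metric comparable to its
$\theta$-th power. By \eqref{eq:size} and \eqref{eq:tau} it is
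quasisymmetrically equivalent to $d_\T$. The formula for the diameter
holds, because $I$ contains points $s,t$ with $\tau(s,t)\asymp|I|$.
\end{proof}

Given a matched pair for a homeomorphism $h$, we will always write
\[
w(I)\coloneqq\diam_{\rho_+}\ph_+(I)\quad\text{and}\quad
\omega(s,t)\coloneqq w(t,|s-t|).
\]
Then $\omega$ is a quasimetric on $\Sone$, and
$\rho_\sigma(s,t)\lesssim\omega(s,t)$ for both signs $\sigma$.

\begin{lemma}\label{lem:matched}
Suppose $h$ admits a matched pair. Then the following statements are
true for $s,t\in\Sone$ and $\sigma\in\{+,-\}$:
\begin{enumerate}
\item $h$ is a quasisymmetry.
\item $\rho_\sigma(s,t)\asymp w(t,r_\sigma(s,t))$, where $r_\sigma(s,t)$
is the least $r\ge0$ with
$|h_\sigma(I(t,r))|\ge\tau(h_\sigma(s),h_\sigma(t))$.
\item There are $a,b\in\Sone$ with $\ph_\sigma(a)=\ph_\sigma(b)$ and
$\omega(t,a)+\omega(b,s)\lesssim\rho_\sigma(s,t)$.
\end{enumerate}
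\end{lemma}

\begin{proof}
By Lemma~\ref{lem:size}~(i) and the matching condition, both $w$ and
$w\circ h^{-1}$ are size functions. Comparing \eqref{eq:size} for these
two functions, we see that $I\mapsto|h(I)|$ is a size function. This
gives (i). Statement (ii) follows from Lemma~\ref{lem:size}~(i). For
(iii) let $h_\sigma(a)$ and $h_\sigma(b)$ realize the minimum in the
definition of $\tau(h_\sigma(t),h_\sigma(s))$, and apply
Lemma~\ref{lem:size}~(i) once at $t$ and once at $s$.
\end{proof}

\section{Weights on the circle}\label{s:weights}

\begin{proposition}\label{prop:pair}
Every transverse quasisymmetry $h$ admits a matched pair.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:size}~(ii) it is enough to find a size function $w$
such that both $w$ and $w\circ h^{-1}$ are balanced.

Let $F_\sigma^k$ be the set of points that belong to a $\sigma$-chord
$\{a,b\}$ with $|a-b|\ge2^{-k}$. By \eqref{eq:trans} we have
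$\dist(F_+^k,F_-^k)\ge\eps2^{-k}$. So there is a $(2^k/\eps)$-Lipschitz
function $\chi_k\colon\Sone\to[0,1]$ that equals $0$ on $F_+^k$ and $1$
on $F_-^k$. For $k\ge2$ and $n\ge1$ we define
\begin{gather*}
g_k(t)\coloneqq\log\frac{|h(I(t,2^{1-k}))|}{|h(I(t,2^{-k}))|},\\
W_n(t)\coloneqq\exp\Big(-\sum_{k=2}^n
\big((1-\chi_k(t))\log2+\chi_k(t)g_k(t)\big)\Big).
\end{gather*}
Since $h$ is a quasisymmetry, $g_k(t)\asymp1$. Suppose
$|s-t|\le2^{-k}$. Intervals of the same radius centered at $s$ and $t$
differ by at most two intervals of length at most $|s-t|$. Hence
\eqref{eq:size} for $I\mapsto|h(I)|$ gives
$|g_k(s)-g_k(t)|\lesssim(2^k|s-t|)^q$. Summing over $k$, we obtain
\[
W_n(s)\asymp W_n(t)\quad\text{if }|s-t|\le2^{-n}.
\]
Moreover, $W_{n+1}/W_n$ stays in a fixed compact subset of $(0,1)$. So we
get a size function by setting $w(I)\coloneqq W_n(t)$, where $t$ is a
center of $I$ and $2^{-n}<|I|\le2^{1-n}$.

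Now let $\{a,b\}$ be a $\sigma$-chord, and $J$ be the shorter interval
with endpoints $a,b$. For $2^{-k}\le|a-b|$ the function $\chi_k$ takes
the value $0$ at both $a$ and $b$ if $\sigma=+$, and the value $1$ if
$\sigma=-$. So the corresponding part of the sum telescopes, and
\[
\frac{w(I)}{w(J)}\asymp\frac{|h_\sigma(I)|}{|h_\sigma(J)|}
\quad\text{if $I$ contains $a$ or $b$, and $|I|\le|J|$.}
\]
Let $I\ni a$ and $I'\ni b$ be intervals with
$|h_\sigma(I)|=|h_\sigma(I')|$. If this length is at most a small
multiple of $|h_\sigma(J)|$, then the last relation gives
$w(I)\asymp w(I')$. Otherwise, the distance of $h_\sigma(I)$ and
$h_\sigma(I')$ is bounded by a multiple of their length, and again
$w(I)\asymp w(I')$. Thus $w\circ h_\sigma^{-1}$ is balanced.
\end{proof}

\section{The geometry of a mating}\label{s:mating}

In this section $h$ is a transverse quasisymmetry and $\rho_+,\rho_-$ is
a matched pair. The next lemma expresses the dichotomy mentioned in the
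introduction.

\begin{lemma}\label{lem:dich}
For all $s,t,u\in\Sone$ we have
\[
\min\{\omega(s,t),\omega(u,t)\}\lesssim\max\{\rho_+(s,t),\rho_-(u,t)\}.
\]
\end{lemma}

\begin{proof}
Denote the maximum by $R$. By Lemma~\ref{lem:matched}~(iii) there are
points with $\ph_+(a)=\ph_+(b)$ and $\ph_-(a')=\ph_-(b')$ such that
$\omega(t,a)$, $\omega(b,s)$, $\omega(t,a')$, $\omega(b',u)$ are all
$\lesssim R$. By \eqref{eq:trans} and \eqref{eq:size},
\[
\min\{\omega(a,b),\omega(a',b')\}\lesssim\omega(a,a')\lesssim R.
\]
This is also true if $a=b$ or $a'=b'$. The statement follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mate}]
(i) Regard $\Sone$ as the boundary of a round disk. By \eqref{eq:linked}
the convex hulls of the fibers of $\ph$ are pairwise disjoint. For each
$n$ the disk is covered by the triangles spanned by the three visits to a
branch point of $T_n$, and by the hulls of the two sides of an edge of
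$T_n$. Letting $n\to\infty$, we see that the hulls of the fibers cover
the disk. By continuity of $\ph$ they form an upper semicontinuous
decomposition. We glue two such disks by $h$. Since no point belongs to
chords of both signs, we obtain an upper semicontinuous decomposition of
a $2$-sphere into non-separating continua. By Moore's theorem \cite{Mo}
the quotient is a $2$-sphere. Each element of the decomposition meets
$\Sone$ in exactly one class of $\sim$, and so this quotient is $X_h$.

A matched pair exists by Proposition~\ref{prop:pair}. We claim that
$\min\{\rho_+,\rho_-\}$ is a quasimetric on $X_h$. It vanishes exactly on
equivalent pairs. For the triangle inequality it suffices to consider the
case $\rho_+(s,t)\le R$ and $\rho_-(u,t)\le R$. By Lemma~\ref{lem:dich}
we may assume $\omega(s,t)\lesssim R$, the other case being symmetric.
Then $\rho_-(s,t)\lesssim R$, and so $\rho_-(s,u)\lesssim R$. This proves
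the claim. For small $\theta>0$ the matched pair
$\rho_+^\theta,\rho_-^\theta$ now gives a mating metric. Every mating
metric induces the quotient topology, since it makes $\ga$ continuous.

\smallskip
(ii) By Lemma~\ref{lem:matched}~(ii) a mating metric satisfies
$d(\ga(s),\ga(t))\asymp w(t,r(s,t))$, where $r=\min\{r_+,r_-\}$ depends
only on $h$. By \eqref{eq:size}, the ratio of two distances from $\ga(t)$
and the ratio of the corresponding values of $r$ control each other. This
implies (ii).

\smallskip
(iii) There are Lipschitz maps $f_\sigma\colon(\T,\rho_\sigma)\to(X_h,d)$
with $\ga=f_\sigma\circ\ph_\sigma$. The trees $(\T,\rho_\sigma)$ are
doubling and of bounded turning. By \eqref{eq:min} a ball of radius $R$
in $X_h$ is covered by the images of one ball of radius $\lesssim R$ from
each tree. So $X_h$ is doubling. For $s,t\in\Sone$ let
\[
E_\sigma(s,t)\coloneqq f_\sigma([\ph_\sigma(s),\ph_\sigma(t)]).
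\]
This continuum joins $\ga(s)$ and $\ga(t)$, has diameter
$\lesssim\rho_\sigma(s,t)$, and lies in $\ga(I)$ for each interval $I$
that contains $s$ and $t$. Hence all sets $\ga(I)$, including $X_h$
itself, are of bounded turning with a uniform constant.

The following claim implies \eqref{eq:llc}.

\smallskip
\emph{Claim.} If $s\ne t$ and both $E_+(s,t)$ and $E_-(s,t)$ meet
$B(z,R)$, then $\ga(s)$ or $\ga(t)$ has distance $\lesssim R$ from $z$.

\smallskip
Both intervals with endpoints $s,t$ are mapped by $\ph_\sigma$ onto a set
containing $[\ph_\sigma(s),\ph_\sigma(t)]$. So there are pairs $\{a,b\}$
and $\{a',b'\}$, both linked with $\{s,t\}$, such that
$\ph_+(a)=\ph_+(b)$, $\ph_-(a')=\ph_-(b')$, and
$\ga(a),\ga(a')\in B(z,R)$. By \eqref{eq:min} and symmetry we may assume
$\rho_+(a,a')=\rho_+(b,a')\lesssim R$. We also have $\rho_-(b',a')=0$. By
Lemma~\ref{lem:dich}, either $\omega(b',a')\lesssim R$, or both
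$\omega(a,a')$ and $\omega(b,a')$ are $\lesssim R$. In each case an
interval of size $\lesssim R$ around $a'$ contains a pair linked with
$\{s,t\}$. It therefore contains $s$ or $t$, and the Claim follows.

\smallskip
Finally, let $I$ and $I'$ be the two intervals with endpoints $s\ne t$.
By \eqref{eq:linked},
\begin{equation}\label{eq:Z}
Z\coloneqq\ga(I)\cap\ga(I')=E_+(s,t)\cup E_-(s,t).
\end{equation}
An interior point of $[\ph_\sigma(s),\ph_\sigma(t)]$ has at least two
preimages under $\ph_\sigma$. By transversality its fiber is therefore a
full class of $\sim$. So the two open arcs are mapped injectively, and
their images are disjoint from each other and from $\ga(s),\ga(t)$. If
$s\sim t$, then exactly one of the arcs is degenerate. In any case $Z$ is
a Jordan curve through $\ga(s)$ and $\ga(t)$.

The image of an interval under $\ph$ is never contained in an arc. Hence
$\ga^{-1}(Z)$ is nowhere dense. So $\ga(I)\setminus Z$ and
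$\ga(I')\setminus Z$ are non-empty, disjoint, and open, and they are the
two sides of $Z$. Two points $x,y\in Z$ can be joined by an arc of
diameter $\lesssim d(x,y)$ in each of $\ga(I)$ and $\ga(I')$. The loop
formed by these arcs separates any two points off the loop that lie on
different components of $Z\setminus\{x,y\}$. By \eqref{eq:llc} one of
these components has diameter $\lesssim d(x,y)$. So $\ga(I)$ is a uniform
quasidisk.
\end{proof}

\section{Rings and quasi-arcs}\label{s:arcs}

From now on $(X,d)$ is a doubling LLC $2$-sphere with $\diam X=1$. By
increasing $L$ we may assume that any two points $x,y$ are joined by an
\emph{arc} of diameter at most $L\,d(x,y)$. Until $\delta$ is fixed in
Section~\ref{s:cells}, constants depend only on $L$ and the doubling
constant, unless we say otherwise.

A \emph{$\lambda$-quasi-arc} is an arc of $\lambda$-bounded turning. We
will use the following theorem of Tukia \cite{Tu}, in the form proved by
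Mackay \cite{Ma}: \emph{in a complete doubling space of bounded turning
any two points are joined by a $\lambda$-quasi-arc, where $\lambda$
depends only on the doubling and bounded turning constants.}

\begin{lemma}\label{lem:ring}
If $z\in X$ and $0<s\le\diam X/(4L)$, then there is a Jordan curve in
$B(z,2s)\setminus B(z,s/2)$ that separates $B(z,s/(2L))$ from
$X\setminus B(z,2Ls)$.
\end{lemma}

\begin{proof}
Pick $y\notin B(z,2Ls)$. The compact set $\{x:d(z,x)=s\}$ separates $z$
from $y$. Since $X$ is a $2$-sphere, each of its neighborhoods contains a
Jordan curve that does the same. The points of $B(z,s/(2L))$ are joined
to $z$ inside $B(z,s/2)$, and the points outside $B(z,2Ls)$ are joined to
$y$ outside $B(z,2s)$.
\end{proof}

The next lemma is a version of \cite[Lemma~3.1]{Ma}.

\begin{lemma}\label{lem:gap}
There is $c\in(0,1)$ such that for each $0<s\le1$ the space $X$ has a
finite cover $\mathcal V(s)$ by continua of diameter at most $s$, any two
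of which either intersect or have distance at least $cs$.
\end{lemma}

\begin{proof}
Take a maximal $s/(10L)$-separated set. For each of its points $x$ choose
a continuum between $B(x,s/(10L))$ and $\overline B(x,s/10)$. Let $M$
bound the number of these points in a ball of radius $2s$, and set
$c=1/(10LM)$. We treat the continua one after another. As long as the
current one is disjoint from an earlier one but has distance $<cs$ from
it, we enlarge it by an arc of diameter at most $Lcs$ that joins the two.
This happens at most $M$ times, and the enlarged set stays in
$\overline B(x,s/5)$.
\end{proof}

We need quasi-arcs that follow a given continuum with increasing accuracy
near their endpoints.

\begin{lemma}\label{lem:cigar}
Let $K\sub X$ be a continuum, $u,v\in K$ be distinct, and
$e(x)\coloneqq\dist(x,\{u,v\})$. Suppose that each $x\in K$ is joined to
each $z\in\{u,v\}$ by a subcontinuum of diameter at most $A\,d(x,z)$.
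Then for $0<\theta<1$ there is a $\lambda$-quasi-arc $J$ from $u$ to $v$,
with $\lambda=\lambda(A,\theta)$, such that for each $y\in J$ there is
$x\in K$ with $d(x,y)\le\theta e(x)$.
\end{lemma}

\begin{proof}
Let $s_n=(c/10)^nd(u,v)$ with $c$ as in Lemma~\ref{lem:gap}, and let
$Q=10/\theta$. We set $K_0=K$. To obtain $K_n$, we add to $K_{n-1}$ all
members of $\mathcal V(s_n)$ that contain a point $x\in K_{n-1}$ with
$e(x)\ge Qs_n$. Let $K_\infty$ be the closure of $\bigcup_nK_n$. By
tracing back the added sets, and by passing to limits, we see that each
$y\in K_\infty$ is joined by a continuum in $K_\infty$
\begin{enumerate}[label=(\alph*)]
\item to $K_n$, with diameter at most $2s_{n+1}$, for each $n$, and
\item to some $x\in K$, with diameter at most $\theta e(x)/5$.
\end{enumerate}
By (b) and Tukia's theorem, it suffices to show that $K_\infty$ is of
bounded turning with a constant depending on $A$ and $\theta$.

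Let $y,y'\in K_\infty$ be distinct. If $d(y,y')>cs_1/2$, then
$\diam K_\infty\lesssim A\,d(y,y')$, and we are done. Otherwise, let
$n\ge1$ be maximal with $d(y,y')\le cs_n/2$. Then $s_n\lesssim d(y,y')$.

Suppose $e(y)\ge2Qs_n$. By (a) we can join $y,y'$ to points
$y_n,y'_n\in K_n$, and these satisfy $e(y_n),e(y'_n)\ge Qs_n$. So each of
them lies in a member of $\mathcal V(s_n)$ that is contained in $K_n$.
These two members intersect, because $d(y_n,y'_n)<cs_n$. Hence $y,y'$ are
joined in $K_\infty$ by a continuum of diameter at most $3s_n$.

If $e(y)<2Qs_n$, then $y$ and $y'$ lie within $3Qs_n$ of the same point
$z\in\{u,v\}$. By (b) and our hypothesis, both are joined to $z$ by
continua in $K_\infty$ of diameter $\lesssim AQs_n$.
\end{proof}

\section{Subdividing the sphere}\label{s:cells}

If $H\sub X$ is a finite $2$-connected graph, then the closures of its
complementary components are closed Jordan regions. We call them
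\emph{tiles}. Vertices, closed edges, and tiles are the \emph{cells} of
$H$.

\begin{proposition}\label{prop:cells}
There are $c_0,C_0>0$ such that for each sufficiently small $\delta>0$
there exist finite $2$-connected graphs $H_1\sub H_2\sub\dots\sub X$,
with all vertices of degree $3$, such that:
\begin{enumerate}
\item each tile of $H_k$ has diameter at most $C_0\delta^k$;
\item disjoint cells of $H_k$ have distance at least $c_0\delta^k$.
\end{enumerate}
\end{proposition}

For the proof we construct a sequence of arcs, called \emph{threads}. They
are grouped into finite generations $k=1,2,\dots$, and $G_k$ denotes the
union of the threads of generation at most $k$. We set $G_0=\emptyset$.
With constants $\eps\in(0,1)$ and $\lambda\ge1$ independent of $\delta$,
the threads will have the following properties:
\begin{enumerate}[label=(T\arabic*)]
\item Each thread is a $\lambda$-quasi-arc.
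\item The endpoints of the threads of generation at most $k$ are all
distinct and have mutual distance at least $\eps\delta^k$.
\item Let $J$ be a thread of generation $k$, and $G$ be the union of all
earlier threads. Then either $\dist(J,G)\ge\eps\delta^k$, or
$\partial J\sub G$ and $\dist(x,G)\ge\eps\dist(x,\partial J)$ for all
$x\in J$.
\end{enumerate}
In the first case of (T3) we call $J$ a \emph{seed}, and in the second a
\emph{bridge}. These conditions imply that $G_k$ is a finite graph with
degrees at most $3$, whose branch points are endpoints of threads.

\begin{lemma}\label{lem:local}
Suppose {\rm(T1)--(T3)} hold up to generation $k$. If $x,y\in G_k$ and
$d(x,y)\le\eps^3\delta^k/5$, then $x$ and $y$ are joined by an arc in
$G_k$ of diameter at most $(3\lambda/\eps)\,d(x,y)$.
\end{lemma}

\begin{proof}
Let $t=d(x,y)$. By (T1) we may assume that $x$ lies on a thread $J$ and
$y$ on an earlier thread $J'$. Then $J$ is a bridge, and it has an
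endpoint $v$ with $d(x,v)\le t/\eps$. So $d(v,y)\le2t/\eps$, and $v$ lies
on a thread $J''$ earlier than $J$. If $J''\ne J'$, the same reasoning
gives an endpoint of $J'$ or $J''$ within $4t/\eps^2<\eps\delta^k$ of
$v$. This contradicts (T2). Hence $J''=J'$, and we can go from $x$ to $v$
in $J$ and from $v$ to $y$ in $J'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cells}]
Suppose $G_{k-1}$ has been constructed. We rescale the metric so that
$\delta^k$ becomes $1$. The constants $\eps$ and $\lambda$ will be
produced in Steps~1--3 without reference to the corresponding constants
for $G_{k-1}$. We choose $\delta$ after them. In particular, we may assume
that the endpoints of the old threads have mutual distance $>1$, that
Lemma~\ref{lem:local} applies to $G_{k-1}$ for distances up to $20L$, and
that $\diam X$ is as large as we wish.

\smallskip
\emph{Step 1. Seeds.} Let $P\sub X$ be a maximal $1$-separated set, and
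$p\in P$. If $G_{k-1}$ meets $B(p,1/4)$, we choose an arc
$\Sigma_p\sub G_{k-1}\cap\overline B(p,1/2)$ of diameter at least $1/4$.
Otherwise, we add a seed $\Sigma_p\sub B(p,1/8)$. By Tukia's theorem we
can take a $\lambda_0$-quasi-arc from $p$ to a point at distance
$\eps_0\coloneqq1/(10\lambda_0)$. Now (T2) and (T3) hold with $\eps_0$ for
the new threads, and $\diam\Sigma_p\ge\eps_0$ for all $p\in P$.

\smallskip
\emph{Step 2. The number of rounds.} We consider the pairs
$(p,q)\in P^2$ with $0<d(p,q)\le3$, and let $U_p=\overline B(p,10L)$. At
any moment of the construction, the \emph{parts} for $(p,q)$ are the set
$G_{k-1}\cap U_p$ (if it is non-empty) and the threads of generation $k$
that meet $U_p$. A \emph{cluster} is a class of parts under the
equivalence relation generated by non-empty intersection. The pair is
\emph{settled} if $\Sigma_p$ and $\Sigma_q$ lie in the same cluster. A
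\emph{move} for an unsettled pair consists of adding a bridge in $U_p$
that joins two of its clusters. This lowers their number by one.

Color the pairs with a bounded number of colors so that the first entries
of two pairs of the same color have distance at least $100L$. We treat
the colors in turn. In a \emph{round} we make one move for each unsettled
pair of the current color. Suppose that, when we begin with a color, each
ball $U_p$ meets at most $m$ threads of generation $k$. Then $m$ rounds
settle all pairs of this color, and afterwards each ball $U_p$ meets at
most $2m$ such threads. Settled pairs remain settled. So the total number
of rounds is bounded, no matter how the bridges are chosen.

\smallskip
\emph{Step 3. A move.} Suppose (T2) and (T3) hold for the threads of
generation $k$ constructed so far, with a constant $\eps'\le\eps_0$. We
show how to carry out a round so that (T1)--(T3) hold for the new threads
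with constants depending only on $\eps'$. In view of Step~2 this produces
$\eps$ and $\lambda$. The moves in a round are far from each other, so we
can consider a single unsettled pair $(p,q)$. Let $G$ be the union of all
present threads, and $Y$ be the set of their endpoints.

The balls $B(z,\eps'/3)$, $z\in Y$, are disjoint, and none of them
contains $\Sigma_p$ or $\Sigma_q$. So we can choose points of $\Sigma_p$
and $\Sigma_q$ outside these balls, and join them by an arc in
$B(p,5L)$. For each $z\in Y$ we take a Jordan curve as in
Lemma~\ref{lem:ring} with $s=\eps'/(6L)$. If our path meets it, we replace
the portion between the first and the last visit by an arc of this curve.
We obtain a path $\beta\sub B(p,6L)$ from $\Sigma_p$ to $\Sigma_q$ with
$\dist(\beta,Y)\ge\kappa\coloneqq\eps'/(12L^2)$.

Let $E$ be the union of the cluster of $\Sigma_p$, and $F$ be the union of
the other parts. These compact sets are disjoint and cover $G\cap U_p$. We
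claim that
\begin{equation}\label{eq:EF}
d(x,y)\ge g\coloneqq\eps'\kappa/4\quad\text{if $x\in E$, $y\in F$,
$\dist(\{x,y\},Y)\ge\kappa/2$,}
\end{equation}
and that it is enough here that one of $x,y$ has distance at least
$\kappa/2$ from $Y$. Indeed, $x$ and $y$ lie on different threads, and the
later one is of generation $k$. By (T3) we have $d(x,y)\ge\eps'$ or
$d(x,y)\ge\eps'(\kappa/2-d(x,y))$.

Set $\eta=g/(20L)$. By what we have just seen, no point of $\beta$ lies
within $\eta$ of both $E$ and $F$. So $\beta$ has a subpath $\beta'$ from a
point $a$ with $\dist(a,E)=\eta$ to a point $b$ with $\dist(b,F)=\eta$
such that $\dist(\beta',G)=\eta$.

We extend $\beta'$ to $G$ as follows. Let $a_0=a$, and suppose
$\dist(a_j,G)=2^{-j}\eta$. Join $a_j$ to a nearest point of $G$ by an arc
of diameter at most $L2^{-j}\eta$. Follow it up to the first point
$a_{j+1}$ at distance $2^{-j-1}\eta$ from $G$. These arcs form a path that
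ends at a point $u\in G$ with $d(a,u)\le2L\eta$. For each point $x$ of this
path, the portion from $x$ to $u$ has diameter at most $4L\dist(x,G)$. In
the same way we go from $b$ to a point $v\in G$. Both $u$ and $v$ have
distance at least $\kappa/2$ from $Y$. So \eqref{eq:EF} gives $u\in E$,
$v\in F$, and $d(u,v)\ge g$.

Let $K$ be the union of $\beta'$ and the two extensions, and
$A=20L/\eta$. Since $\diam K\le20L$, the hypothesis of
Lemma~\ref{lem:cigar} holds, and $\dist(x,G)\ge e(x)/A$ for $x\in K$. With
$\theta=1/(2A)$ this lemma gives a quasi-arc $J\sub B(p,7L)$ from $u$ to
$v$ such that
\[
\dist(y,G)\ge\dist(y,\partial J)/(4A)\quad\text{for }y\in J.
\]
This is the desired bridge.

\smallskip
\emph{Step 4. Small cycles.} Now all pairs are settled. The threads of
generation $k$ have diameter at most $20L$. By Lemma~\ref{lem:local} the
set $G_{k-1}\cap U_p$ lies in a subcontinuum of $G_{k-1}$ of bounded
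diameter. So for each pair $(p,q)$ the set $\Sigma_p\cup\Sigma_q$ lies in a
subcontinuum of $G_k$ of bounded diameter.

\smallskip
\emph{Claim.} Each $x\in X$ lies in an open Jordan region of diameter at
most $C_0$ whose boundary is contained in $G_k$.

\smallskip
Let $s$ be a large constant, $y\notin B(x,3Ls)$, and $\Gamma$ be the curve
given by Lemma~\ref{lem:ring} for $x$ and $s$. We cut $\Gamma$ into arcs of
diameter at most $1$ by points $z_i$, and choose $p_i\in P\cap B(z_i,1)$ and
$y_i\in\Sigma_{p_i}$. Join $y_i$ to $y_{i+1}$ in $G_k$, and $z_i$ to $y_i$
in $X$, by paths of bounded diameter. This gives a closed path in $G_k$
that differs from $\Gamma$ by a sum of loops of bounded diameter near
$\Gamma$. If $s$ is large enough, then by \eqref{eq:llc} none of these
loops separates $x$ from $y$. So the closed path has winding number $\pm1$
in $X\setminus\{x,y\}$. Hence it contains a Jordan curve that separates
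$x$ from $y$. This curve lies in $B(x,3s)$. By \eqref{eq:llc} its side
containing $x$ lies in $B(x,3Ls)$. The Claim follows.

\smallskip
\emph{Step 5. The graph $H_k$.} There are finitely many regions as in the
Claim, and the maximal ones cover $X$. If two maximal regions intersect,
then so do their boundaries, because neither contains the other and
together they do not cover $X$. In a graph with degrees at most $3$, two
cycles that meet share an edge. Since $X$ is connected, all these
boundaries lie in one maximal $2$-connected subgraph $H_k$ of $G_k$. We
regard only its points of degree $3$ as vertices. Each tile of $H_k$ lies
in the closure of one of the regions, and (i) follows. For $k\ge2$ the
graph $H_{k-1}$ is $2$-connected and too large to lie in one of the
regions. So it has a cycle that meets one of their boundaries, and hence
$H_{k-1}\sub H_k$.

An arc in $G_k$ with endpoints in $H_k$ lies in $H_k$. If it joins two
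disjoint cells that are vertices or edges, then it contains two distinct
vertices, and so it has diameter at least $\eps$ by (T2). Therefore
Lemma~\ref{lem:local} gives (ii) for such cells. The case of tiles follows,
because an arc from a tile to a disjoint cell meets the boundary of the
tile.
\end{proof}

We call the cells of $H_k$ \emph{$k$-cells}, and use this prefix in the
same way for vertices, edges, and tiles. By (i), (ii), and the doubling
property, a tile has at most $N_0$ edges, where $N_0$ does not depend on
$\delta$. We now fix $\delta$ so small that
\begin{equation}\label{eq:delta}
(2N_0+10)\,C_0\delta<c_0 .
\end{equation}
Then no $(k+1)$-tile meets two disjoint $k$-cells, and each $k$-edge
consists of more than $2N_0+10$ edges of $H_{k+1}$. In the following,
constants may depend on $\delta$.

A \emph{$k$-disk} is a closed Jordan region that is a union of $k$-tiles.

\begin{lemma}\label{lem:cross}
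Let $D$ be a $k$-disk, and $e,e'$ be distinct $k$-edges in $\partial D$.
Then $H_{k+1}$ contains a crosscut of $D$ from an interior point of $e$ to
an interior point of $e'$.
\end{lemma}

\begin{proof}
If we remove the interiors of $e$ and $e'$ from $\partial D$, two disjoint
connected sets $E$ and $F$ remain. They are unions of $k$-cells. Color a
$(k+1)$-tile in $D$ black if it meets $E$, and white otherwise. All tiles
that meet $F$ are white. Since $H_{k+1}$ is trivalent, the edges between
black and white tiles form disjoint cycles and crosscuts. The crosscuts end
exactly where the color changes along $\partial D$. There is no change on
$E\cup F$, and there is an odd number of changes on $e$. So some crosscut
joins $e$ to $e'$.
\end{proof}

A point is \emph{$n$-free} if for each $k\ge n$ it lies in a
$(k+1)$-edge that is contained in the interior of a $k$-edge. Every
$n$-edge contains an $n$-free point, and such a point is never a vertex.
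For $k\ge n$ it has distance at least $c_0\delta^{k+1}$ from all
$k$-vertices and from all $k$-edges that do not contain it.

\section{Circuits}\label{s:circuits}

A \emph{circuit of level $n$} consists of a cyclically ordered family of
$n$-disks $W_1,\dots,W_m$, $m\ge2$, and points
$p_i\in\partial W_{i-1}\cap\partial W_i$. We require that the disks cover
$X$ and have disjoint interiors, and that the points are $n$-free and lie
in distinct $n$-edges. We call the disks \emph{rooms} and the points
\emph{gates}. The room $W_i$ has the \emph{entrance} $p_i$ and the
\emph{exit} $p_{i+1}$. A circuit of level $n$ is also one of every higher
level. A \emph{refinement} arises by subdividing each room into a chain of
rooms that leads from its entrance to its exit, with all new gates in its
interior.

\begin{lemma}\label{lem:refine}
Every circuit of level $n$ has a refinement of level $n+N_0+4$ in which
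each room is contained in an $n$-tile.
\end{lemma}

\begin{proof}
We fix a room $W$. Choose a sequence of distinct $n$-tiles in $W$ from
its entrance to its exit such that consecutive tiles share an edge. On one
such edge for each consecutive pair we put an $n$-free gate. We now insert
the remaining $n$-tiles of $W$ into this chain one at a time.

Let $F$ be an unused tile that shares an $n$-edge $e$ with a used tile
$F'$. Suppose $F'$ has so far been cut into rooms by $i$ crosscuts in
$H_{n+4+i}$. We will make one cut for each tile inserted across an edge of
$F'$, and so $i<N_0$. There is an $(n+1)$-edge $f\sub e$ with no endpoint
of these crosscuts in its interior. It lies on the boundary of a single
room $W'\sub F'$, and it contains no gate.

The entrance and the exit of $W'$ divide $\partial W'$ into two arcs
$\beta\supset f$ and $\beta'$. Choose three disjoint $(n+2)$-edges
$f_1,f_2,f_3\sub f$, in this order on the way from the entrance to the
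exit, and $(n+2)$-free points $g\in f_1$ and $g'\in f_3$. All gates in our
construction are $(n+2)$-free and lie in distinct $(n+2)$-edges. So the
endpoints of $\beta'$ have distance at least $c_0\delta^{n+3}$. By
\eqref{eq:delta} the arc $\beta'$ contains an $(n+4+i)$-edge.
Lemma~\ref{lem:cross} gives a crosscut of $W'$ in $H_{n+5+i}$ from $f_2$
to this edge. Its endpoints are vertices, and hence are not gates.

The crosscut divides $W'$ into a disk $W'_1$ containing the entrance and
$g$, and a disk $W'_2$ containing $g'$ and the exit. We replace $W'$ by the
chain $W'_1,F,W'_2$ with the new gates $g$ and $g'$. After finitely many
steps all tiles in $W$ have been used.
\end{proof}

Let $\mathcal C_0$ be a circuit of level $1$ with two rooms, namely a
$1$-tile and the closure of its complement. Set $n_j=1+j(N_0+6)$ and
$r_j=\delta^{n_j}$. By applying Lemma~\ref{lem:refine} with $n=n_j+2$, we
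obtain successive refinements $\mathcal C_j$ of level $n_j$. We call their
rooms and gates \emph{$j$-rooms} and \emph{$j$-gates}. Each $(j+1)$-room
has diameter at most $C_0\delta^2r_j$, and distinct $j$-gates have distance
at least $c_0\delta r_j$. So $j$-rooms have diameter $\asymp r_j$. Disjoint
$j$-rooms have distance at least $c_0r_j$.

We fix an orientation of $X$. The entrance and the exit of a room divide
its boundary into a left arc and a right arc. We call them its
\emph{$+$-arc} and its \emph{$-$-arc}. Let $A_j^\sigma$ be the union of
the $\sigma$-arcs of all $j$-rooms.

\begin{lemma}\label{lem:trees}
For $j\ge0$ and $\sigma\in\{+,-\}$ the following statements are true:
\begin{enumerate}
\item $A_j^\sigma$ is a finite tree with degrees at most $3$. Its tips are
the $j$-gates, and these are the only points of $A_j^+\cap A_j^-$. The
$\sigma$-arcs of the $j$-rooms, in their cyclic order, form the walk
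around $A_j^\sigma$.
\item Regard only the tips and branch points of $A_j^\sigma$ as vertices.
Then the edges of $A_j^\sigma$ have diameter $\asymp r_j$.
\item $A_{j+1}^\sigma$ arises from $A_j^\sigma$ by attaching trees at
interior points of edges. Each of these trees lies in a $j$-room. Each
edge of $A_j^\sigma$, together with the trees attached to it, consists of
a bounded number of edges of $A_{j+1}^\sigma$.
\item Traverse an edge of $A_j^\sigma$ in either direction, and write $\lt$
or $\rt$ for each tree attached on the left or on the right. Then this word
contains $\lt\rt\lt\rt$ as a subsequence.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Draw a Jordan curve $\Gamma$ that crosses each $j$-room once, from its
entrance to its exit. It meets the boundaries of the rooms only in the
gates. The sets $A_j^+$ and $A_j^-$ are the portions of these boundaries
in the two closed sides of $\Gamma$. They are connected subsets of
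$H_{n_j}$, and their points of degree one are the gates. A cycle in
$A_j^\sigma$ would bound a region disjoint from $\Gamma$. This region would
contain a room, which is impossible. The complement of $A_j^\sigma$ in its
side of $\Gamma$ consists of one region for each room, between its
$\sigma$-arc and $\Gamma$. This gives the last assertion.

(ii) Each edge lies in the boundary of a $j$-room. Its endpoints are
$j$-gates or $n_j$-vertices, and so they have distance at least
$c_0\delta r_j$.

(iii) A curve $\Gamma$ for $\mathcal C_{j+1}$ also serves for
$\mathcal C_j$. Hence $A_j^\sigma\sub A_{j+1}^\sigma$. Tips remain tips, and
degrees do not exceed $3$. So the new trees are attached at interior points
of edges. Apart from its root, such a tree is disjoint from
$A_j^+\cup A_j^-$, and so it lies in one $j$-room. The bound follows from
the doubling property and the separation of the vertices in (ii).

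(iv) By \eqref{eq:delta} an edge contains four disjoint subarcs in its
interior, each of diameter larger than $C_0\delta^2r_j$. None of them lies
in a single $(j+1)$-room. So on each side of each subarc there is a point
where the adjacent $(j+1)$-room changes. This point is not a gate, because
it is not a tip. Hence a tree of $A_{j+1}^\sigma$ is attached there on the
given side.
\end{proof}

\section{Recognizing the trees}\label{s:recog}

In this section we fix $\sigma$ and write $A_j=A_j^\sigma$. We orient $X$
so that the walk in Lemma~\ref{lem:trees}~(i) goes around $A_j$ in the same
sense as the walk around $T_n$. Statement (iv) of that lemma holds for
either orientation.

A subtree of $\T$ is \emph{standard} if it arises from $T_0$ by finitely
many applications of the rule to single edges. Its edges may have different
levels.

\begin{lemma}\label{lem:parse}
There are trees $\widetilde A_0=A_0$ and
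$A_{2j-1}\sub\widetilde A_j\sub A_{2j}$ for $j\ge1$, whose tips are gates,
and standard trees $T_0=S_0\sub S_1\sub\dots$ with the following
properties:
\begin{enumerate}
\item There are isomorphisms of planar trees from $\widetilde A_j$ to
$S_j$, and each of them extends the previous one on the vertices.
\item Each edge $e'$ of $S_{j+1}$ grows on an edge $e$ of $S_j$, and
$1\le\lev(e')-\lev(e)\le C$.
\item The levels of two adjacent edges of $S_j$ differ by at most $C$.
\end{enumerate}
Here $C$ is independent of $j$.
\end{lemma}

\begin{proof}
Suppose $\widetilde A_j$ and $S_j$ are given. The tree $A_{2j+1}$ arises
from $\widetilde A_j$ by attaching trees at interior points of edges. By
Lemma~\ref{lem:trees}~(iii), an edge of $\widetilde A_j$ and the trees
attached to it consist of a bounded number of edges of $A_{2j+1}$. We
decompose each attached tree into arcs: first we take an arc from its root
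to a tip, and then we do the same in the remaining subtrees. These arcs and
the edges of $\widetilde A_j$ will be called \emph{stems}. We give each stem
a direction. The branch points in its interior then spell a word in $\lt$
and $\rt$.

A \emph{twig} is an arc in $A_{2j+2}$ that leaves $A_{2j+1}$ at once and
ends at a tip. We add twigs to each stem as follows: one on the right just
after each letter $\lt$, one on the left just before each letter $\rt$, one
on the left at the very beginning, and one on the right at the very end. On
a single edge of $A_{2j+1}$ this requires a subsequence of one of the words
$\lt\lt$, $\rt\lt$, $\rt\rt$, $\lt\rt$. By Lemma~\ref{lem:trees}~(iv) such
twigs exist. Let $\widetilde A_{j+1}$ be the union of $A_{2j+1}$ and the
twigs. The word of each stem now has the form
\[
\lt\,(\lt\rt)^m\,\rt,\qquad m\ge0 .
\]

Suppose a stem has been matched with an edge in $\T$. We apply the rule to
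this edge and match the two division points with the first and the last
letter. If $m\ge1$, we apply the rule to the middle third and match the
division points with the first pair $\lt\rt$. We continue on the last third
of that edge with the next pair, and so on. The edges attached by the rule
lie on the correct sides, and we match them with the stems and twigs
attached at the corresponding points. Starting with the edges of
$\widetilde A_j$, we treat all stems in this way. This gives $S_{j+1}$ and
the isomorphism in (i).

On each edge of $S_j$ the rule has been used at least once, and only a
bounded number of times. This proves (ii). So the three edges at a new
vertex have levels that differ by at most $C$. The first and the last third
of an edge of $S_j$ are not divided further. Hence in each later step the
levels of all edges at this vertex increase by exactly $1$, and (iii)
follows.
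\end{proof}

By (ii) the trees $S_j$ exhaust $\bigcup_nT_n$. So we can identify the set
$V$ of all vertices of the trees $T_n$ with the set of all vertices of the
trees $A_j$. Then the tips correspond to the gates. For $x,y\in V$ let
$\rho_\sigma(x,y)$ be the $d$-diameter of the arc from $x$ to $y$ in
$\bigcup_jA_j$. This is a metric on $V$.

\begin{lemma}\label{lem:rho}
The metric $\rho_\sigma$ extends to a metric on $\T$ that is
quasisymmetrically equivalent to $d_\T$.
\end{lemma}

\begin{proof}
For $x\in V$ let $\ell_j(x)$ be the level of an edge of $S_j$ whose piece
contains $x$. By Lemma~\ref{lem:parse}~(iii) the choice of the edge matters
only up to a bounded error. By Lemma~\ref{lem:parse}~(ii) we have, with a
larger constant $C$,
\begin{equation}\label{eq:levels}
(j-i)-C\le\ell_j(x)-\ell_i(x)\le C(j-i)+C\quad\text{for }i\le j.
\end{equation}
By Lemma~\ref{lem:trees}, an edge of $\widetilde A_j$ has $d$-diameter
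$\asymp r_{2j}$. The same is true for its union with everything that is
later attached to it.

For distinct $x,y\in V$ let $m=m(x,y)$ be the largest $j$ such that $x$ and
$y$ lie in the pieces of two equal or adjacent edges of $S_j$. Then $[x,y]$
lies in the union of these two pieces. On the other hand, $[x,y]$ contains
a full edge of $S_{m+1}$ that is equal or adjacent to an edge whose piece
contains $x$. Therefore
\[
\rho_\sigma(x,y)\asymp r_{2m}\quad\text{and}\quad
d_\T(x,y)\asymp3^{-\ell_m(x)} .
\]
By \eqref{eq:levels}, the ratio of the distances from $x$ to $y$ and to $z$
and the difference $m(x,y)-m(x,z)$ control each other, in either metric. So
the two metrics are quasisymmetrically equivalent on $V$. Since $V$ is dense
in $\T$, the statement follows by completion.
\end{proof}

\section{Unmating}\label{s:unmate}

We now apply the previous section to both signs and obtain metrics $\rho_+$
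and $\rho_-$ on $\T$.

\begin{proof}[Proof of Theorem~\ref{thm:unmate}]
For each sign $\sigma$, a gate $p$ corresponds to a tip of some $T_n$. Let
$t_\sigma(p)\in\Sone$ be the time at which $\ph$ visits this tip. By
Lemma~\ref{lem:trees}~(i) and Lemma~\ref{lem:parse}~(i), both maps
$t_\sigma$ preserve the cyclic order of the gates. Their images are dense.
So $t_-\circ t_+^{-1}$ extends to an orientation-preserving homeomorphism
$h$ of $\Sone$. We define $\ga(t_+(p))\coloneqq p$. Then $\ph_\sigma(t_+(p))$
is the tip that corresponds to $p$ in the tree of sign $\sigma$.

\smallskip
\emph{Step 1. The metrics are matched.} For a $j$-room $W$ let $I_W$ be the
interval from the time of its entrance to the time of its exit. The gates
with times in $I_W$ lie in $W$. For $i\ge j$ the $\sigma$-arcs of the
$i$-rooms in $W$ form a connected subset of $W\cap A_i^\sigma$. This subset
contains the $\sigma$-arc of $W$ and the $i$-gates in question. Since these
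times are dense in $I_W$, it follows that
\[
\diam_{\rho_\sigma}\ph_\sigma(I_W)\asymp r_j .
\]
For an arbitrary interval $I$, let $j$ be minimal such that $I\supset I_W$
for some $j$-room $W$. Then $I$ is covered by two of the intervals for level
$\max\{j-1,0\}$. Hence $\diam_{\rho_\sigma}\ph_\sigma(I)\asymp r_j$ for both
signs. So $\rho_+,\rho_-$ is a matched pair, and $h$ is a quasisymmetry by
Lemma~\ref{lem:matched}~(i). We also see that $I$ contains the times of two
gates at distance $\gtrsim w(I)$.

\smallskip
\emph{Step 2. The formula for $d$.} Let $s,t$ be the times of distinct gates
$p,q$. By definition, $d(p,q)\le\rho_\sigma(s,t)$ for both signs. For the
opposite inequality we may assume that $d(p,q)<c_0r_0$. Let $j$ be maximal
with $d(p,q)<c_0r_j$, and choose $j$-rooms $W,W'$ with $s\in I_W$ and
$t\in I_{W'}$. These rooms intersect. So their boundaries have a common
point, and this point lies in $A_j^\sigma$ for some $\sigma$. It belongs to
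the $\sigma$-arcs of both rooms, because $A_j^+$ and $A_j^-$ meet only in
gates. By the observation in Step~1, the arc from $p$ to $q$ in the tree of
sign $\sigma$ lies in $W\cup W'$. Hence
$\rho_\sigma(s,t)\lesssim r_j\lesssim d(p,q)$.

This proves \eqref{eq:min} for the times of gates. So $\ga$ extends to a
continuous map $\Sone\to X$ that satisfies \eqref{eq:min} everywhere. It is
onto, because the gates are dense in $X$. Moreover, $\ga(s)=\ga(t)$ if and
only if $\ph_+(s)=\ph_+(t)$ or $\ph_-(s)=\ph_-(t)$. By Step~1 we have
\begin{equation}\label{eq:diam}
\diam\ga(I)\asymp w(I)\quad\text{for all intervals }I.
\end{equation}

\smallskip
\emph{Step 3. Transversality.} Let $\{a,b\}$ be a $+$-chord, $\{a',b'\}$ be
a $-$-chord, and $R>\omega(a,a')$. Then
\[
d(\ga(b),\ga(b'))=d(\ga(a),\ga(a'))\lesssim R .
\]
So $\rho_\sigma(b,b')\lesssim R$ for some $\sigma$. If $\sigma=+$, then
$\rho_+(a',b')\lesssim R$, while $\rho_-(a',b')=0$. If $\sigma=-$, then
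$\rho_-(a,b)\lesssim R$, while $\rho_+(a,b)=0$. In any case one of the two
chords, call it $\{s,t\}$ with $s\in\{a,a'\}$, satisfies
$\rho_\pm(s,t)\lesssim R$ for both signs.

Let $I,I'$ be the two intervals with endpoints $s,t$. The identity
\eqref{eq:Z} only uses \eqref{eq:linked} and \eqref{eq:min}, and so it
applies here. It shows that $\ga(I)\cap\ga(I')$ lies in a ball of radius
$\lesssim R$ around $\ga(s)$. The two closed sets $\ga(I)$ and $\ga(I')$
cover $X$. By \eqref{eq:llc} one of them has diameter $\lesssim R$. So
\eqref{eq:diam} gives $\omega(s,t)\lesssim R$. We conclude that
$\omega(s,t)\lesssim\omega(a,a')$. Since $s\in\{a,a'\}$, it follows from
\eqref{eq:size} that $|s-t|\lesssim|a-a'|$. This is \eqref{eq:trans}.

\smallskip
Thus $h$ is a transverse quasisymmetry, $\ga$ induces a bijection from $X_h$
to $X$, and $d$ corresponds to a mating metric.
\end{proof}

The doubling and LLC conditions are invariant under quasisymmetries. So
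Theorem~\ref{main} follows from Theorems~\ref{thm:mate}
and~\ref{thm:unmate}.

\section{Remarks and open problems}\label{s:remarks}

Condition \eqref{eq:trans} cannot be omitted. Step~3 in the previous section
shows that it holds whenever an LLC space is the image of a curve that
satisfies \eqref{eq:min} and \eqref{eq:diam} for a matched pair.

By Theorem~\ref{main} and Theorem~\ref{thm:mate}~(ii), every quasisymmetric
invariant of a doubling LLC sphere is a function of one circle map. Our
results do not say how to compute such invariants. In particular, they do not
decide which matings are quasispheres. It would be interesting to have a
criterion for this in terms of $h$ alone. This would be a version for two
trees of the welding results in \cite{LR}. More generally, one can ask for a
formula for the conformal dimension of $X_h$.

The map $h$ in Theorem~\ref{thm:unmate} depends on many choices, and we do
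not know when two transverse quasisymmetries give equivalent spheres. The
construction also ignores any symmetries of $X$. If $X$ carries a group
action or an expanding map, then the trees found here will in general not be
invariant. For invariant curves and trees see \cite{CL,Me13}.

\begin{thebibliography}{BM22}

\bibitem[Bo06]{Bo06} M.~Bonk, \emph{Quasiconformal geometry of fractals},
Proc. ICM Madrid 2006, Vol.~II, 1349--1373.

\bibitem[BK02]{BK} M.~Bonk and B.~Kleiner, \emph{Quasisymmetric
parametrizations of two-dimensional metric spheres}, Invent. Math. 150
(2002), 127--183.

\bibitem[BM17]{BM17} M.~Bonk and D.~Meyer, \emph{Expanding Thurston Maps},
Amer. Math. Soc., 2017.

\bibitem[BM20]{BM20} M.~Bonk and D.~Meyer, \emph{Quasiconformal and geodesic
trees}, Fund. Math. 250 (2020).

\bibitem[BM22]{BM22} M.~Bonk and D.~Meyer, \emph{Uniformly branching trees},
Trans. Amer. Math. Soc. 375 (2022).

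\bibitem[CL26]{CL} D.~Calegari and I.~Loukidou, \emph{CaTherine wheels},
arXiv:2604.24619.

\bibitem[CT07]{CT} J.~W.~Cannon and W.~P.~Thurston, \emph{Group invariant
Peano curves}, Geom. Topol. 11 (2007), 1315--1355.

\bibitem[Do83]{Do} A.~Douady, \emph{Syst\`emes dynamiques holomorphes},
S\'eminaire Bourbaki, Ast\'erisque 105--106 (1983).

\bibitem[DMS]{DMS} B.~Duplantier, J.~Miller, and S.~Sheffield,
\emph{Liouville quantum gravity as a mating of trees}, Ast\'erisque 427
(2021).

\bibitem[He01]{He} J.~Heinonen, \emph{Lectures on Analysis on Metric
Spaces}, Springer, 2001.

\bibitem[IV26]{IV} F.~Ioannidis and V.~Vellis, \emph{Quasiconformal
uniformization and extension for planar trees}, arXiv:2610.14236.

\bibitem[LR]{LR} P.~Lin and S.~Rohde, \emph{Conformal welding of dendrites},
preprint.

\bibitem[LRR]{LRR} A.~Lohvansuu, K.~Rajala, and M.~Rasimus,
\emph{Quasispheres and metric doubling measures}, arXiv:1701.06345.

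\bibitem[Ma08]{Ma} J.~M.~Mackay, \emph{Existence of quasi-arcs}, Proc. Amer.
Math. Soc. 136 (2008), 3975--3981.

\bibitem[Me09]{Me} D.~Meyer, \emph{Expanding Thurston maps as quotients},
arXiv:0910.2003.

\bibitem[Me13]{Me13} D.~Meyer, \emph{Invariant Peano curves of expanding
Thurston maps}, Acta Math. 210 (2013), 95--171.

\bibitem[Mi94]{Mi} Y.~N.~Minsky, \emph{On rigidity, limit sets, and end
invariants of hyperbolic $3$-manifolds}, J. Amer. Math. Soc. 7 (1994),
539--588.

\bibitem[Mo25]{Mo} R.~L.~Moore, \emph{Concerning upper semi-continuous
collections of continua}, Trans. Amer. Math. Soc. 27 (1925), 416--428.

\bibitem[Ra17]{Ra} K.~Rajala, \emph{Uniformization of two-dimensional metric
surfaces}, Invent. Math. 207 (2017), 1301--1375.

\bibitem[Tu96]{Tu} P.~Tukia, \emph{Spaces and arcs of bounded turning},
Michigan Math. J. 43 (1996), 559--584.

\bibitem[TV80]{TV} P.~Tukia and J.~V\"ais\"al\"a, \emph{Quasisymmetric
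embeddings of metric spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math. 5 (1980),
97--114.

\end{thebibliography}

\end{document}
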